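\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Pro}{Proposition}
\newtheorem{Lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem*{Def}{Definition}
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}

\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{{\bf Pointwise growth of geodesics and topological entropy}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed Riemannian manifold and $n_T(p,q)$ the number of geodesics of length at most $T$ from $p$ to $q$. By a formula of Ma\~n\'e, the mean of $n_T$ on $M\times M$ grows at the rate of the topological entropy. On a surface, Burns and Paternain proved that the mean of $n_T(p,\cdot)$ has this growth for an open set of points $p$.

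We treat the higher dimensions. The set of such points always contains a disc of dimension two, but it can have measure zero in every dimension at least three. Moreover, every closed manifold of dimension at least four has metrics for which the growth rate of $n_T(p,q)$ is an arbitrarily small fraction of the entropy for almost every pair $(p,q)$.
\end{abstract}

Classification: 37B40, 37D25, 53C22, 53D25.

\section*{{\bf Introduction}}

Let $M$ be a closed connected $C^\infty$ Riemannian manifold of dimension $d\geq 2$. We write $\pi:SM\to M$ for the unit tangent bundle, $\varphi_t$ for the geodesic flow, $\gamma_v(t)=\pi(\varphi_tv)$ for the geodesic of a vector $v$, and $h_{top}$ for the topological entropy of the flow.

Let $n_T(p,q)$ be the number of geodesic segments of length at most $T$ from $p$ to $q$. R. Ma\~n\'e proved in \cite{Ma} that
$$h_{top}=\lim_{T\to\infty}\frac1T\log\int_{M\times M}n_T(p,q)\,dp\,dq .$$
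This formula does not say which points carry the entropy. The following quantities describe what is seen from a point or from a pair of points.

\begin{Def}
For $p,q\in M$, put $N_T(p)=\int_Mn_T(p,q')\,dq'$ and
$$\sigma_p=\limsup_{T\to\infty}\frac1T\log N_T(p),\qquad \sigma(p,q)=\limsup_{T\to\infty}\frac1T\log n_T(p,q).$$
We call $\Omega$ the set of $p\in M$ such that $\frac1T\log N_T(p)$ converges to $h_{top}$.
\end{Def}

Ma\~n\'e showed that $n_T(p,q)$ grows at the rate $h_{top}$ for all pairs when there are no conjugate points, and he asked if this holds for almost every pair in general.

For surfaces, the situation was clarified by K. Burns and G. Paternain \cite{BP2}. The answer to this question is negative: there are metrics on $S^2$ with $\sigma_p<h_{top}$ on an open set. However, the entropy of a surface is always seen from some open set of points: $\Omega$ has non-empty interior (Theorem 2.3 in \cite{BP2}).

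The proof of this last result relies on the fact that, for a surface, an ergodic measure with positive entropy is hyperbolic. Hyperbolicity is also the source of the recent lower bounds for the number of chords obtained through barcode entropy (see \cite{Me} and \cite{Fe}). When $d\geq3$, zero exponents can occur transversally to the flow. To our knowledge, it has remained open whether the theorem of Burns and Paternain holds in this case, whether $h_{top}$ is at least the essential supremum of $\sigma_p$ or of $\sigma(p,q)$, and even whether $\Omega$ is non-empty. These are the problems that we consider here.

We will use two upper bounds for $\sigma_p$. The first one is Proposition 2.2 in \cite{BP2}, a consequence of Yomdin's theorem \cite{Yo} and of the Borel--Cantelli lemma.

\begin{Pro}\label{known}
Let $X\subset SM$ be a closed invariant set which contains $\pi^{-1}(p)$. Then $\sigma_p\leq h_{top}(\varphi_{|X})$. Moreover $\sigma(p,q)\leq\sigma_p$ for almost every $q$.
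\end{Pro}

The second one is elementary and is proved in Section \ref{properties}. Along a unit speed geodesic $\gamma$, let $\kappa(t)$ be the norm of the curvature operator $R(\cdot,\gamma'(t))\gamma'(t)$.

\begin{Pro}\label{curvature}
Let $a,b>0$. If $\int_0^T\kappa\leq a^2T+b$ for all $T\geq0$, the Jacobi fields along $\gamma$ and their derivatives are $O(e^{aT})$. If this condition holds with the same $a,b$ for all the geodesics starting from $p$, then $\sigma_p\leq(d-1)a$.
\end{Pro}

Our first Theorem is a lower bound which needs no hyperbolicity.

\begin{Thm}\label{th1}
Let $\mu$ be an ergodic invariant probability measure of the geodesic flow, with entropy $h_\mu>0$ and with $k$ positive Lyapunov exponents. There is an embedded $C^1$ disc $D\subset M$ of dimension $k+1\geq2$ such that every $p\in D$ satisfies
$$\liminf_{T\to\infty}\frac1T\log N_T(p)\geq h_\mu ,$$
and $\sigma(p,q)\geq h_\mu$ for all $q$ in a residual subset of $\pi(\supp\mu)$.

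In particular, for every metric, $\Omega$ contains a disc of dimension $2$ and there are pairs with $\sigma(p,q)\geq h_{top}$.
\end{Thm}

For $d=2$ this gives back the theorem of Burns and Paternain. Already for $d=3$, the dimension $2$ cannot be improved:

\begin{Thm}\label{th2}
There is a $C^\infty$ metric on $S^3$ such that $\sigma_p<h_{top}$ for every $p$ outside an embedded $2$-sphere. In particular $\Omega$ has measure zero and $\sigma(p,q)<h_{top}$ for almost every pair.
\end{Thm}

From dimension four on, almost all the entropy can be hidden from almost all the points, whatever the manifold:

\begin{Thm}\label{th3}
Let $M$ be a closed connected manifold of dimension $d\geq4$ and $\epsilon>0$. There are a $C^\infty$ metric on $M$ and a compact set $E\subset M$ of Hausdorff dimension $3$ such that
$$h_{top}\geq1\qquad\mbox{and}\qquad\sigma_p\leq\epsilon\quad\mbox{for every }p\notin E .$$
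In particular $\sigma(p,q)\leq\epsilon$ for almost every pair.
\end{Thm}

So $h_{top}=\max_p\sigma_p$ in all dimensions, the set $\Omega$ is forced to have positive measure only in dimension $2$, and for $d\geq4$ the entropy is in general not the essential supremum of $\sigma_p$ or of $\sigma(p,q)$.

\begin{Rem}
We do not decide whether $h_{top}$ is always the essential supremum of these functions when $d=3$. Note also that $\sigma(p,q)$ can exceed $h_{top}$ at exceptional pairs \cite{BP1}, which is why Theorem \ref{th1} states an inequality for pairs.
\end{Rem}

The paper has two sections. The first one contains the proof of Proposition \ref{curvature} and three Lemmas of Riemannian geometry. The second one begins with the facts that we need from Pesin's theory, and continues with the proofs of the three Theorems.

\section{\bf Proofs of the preliminary properties}\label{properties}

For a vector field $J$ along a curve, $J'$ is its covariant derivative and $\|J(s)\|=(|J(s)|^2+|J'(s)|^2)^{1/2}$. The letter $C$ denotes positive constants which may change from line to line.

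\begin{proof}[Proof of Proposition \ref{curvature}]
If $J$ is a Jacobi field, the function $f=a^2|J|^2+|J'|^2$ satisfies
$$f'\leq2(a^2+\kappa)|J||J'|\leq(a+\kappa/a)f ,$$
so $f(T)\leq e^{2aT+b/a}f(0)$. By the area formula for $\exp_p$,
$$N_T(p)=\int_0^T\int_{\pi^{-1}(p)}|J_1(t)\wedge\cdots\wedge J_{d-1}(t)|\,dv\,dt ,$$
where the $J_i$ are Jacobi fields along $\gamma_v$ such that $J_i(0)=0$ and $(J_i'(0))$ is an orthonormal basis of $v^\perp$. Hence $N_T(p)=O(e^{(d-1)aT})$.
\end{proof}

A space of Jacobi fields is Lagrangian if it has dimension $d$ and if the Wronskian $\langle J_1',J_2\rangle-\langle J_1,J_2'\rangle$ vanishes on it. The next Lemma is the classical twist property (see \cite{Ma} and \cite{Pa}).

\begin{Lem}\label{twist}
Let $\mathcal L$ be a Lagrangian space of Jacobi fields along a unit speed geodesic. The times at which a non-zero element of $\mathcal L$ vanishes are isolated. Moreover, every interval of length $a>0$ contains a time $t$ such that $\|J(t)\|\leq C_a|J(t)|$ for all $J\in\mathcal L$, where $C_a$ depends only on $M$ and $a$.
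\end{Lem}

\begin{proof}
Take a basis $J_1,\dots,J_d$ of $\mathcal L$ whose first $m$ elements span the fields which vanish at $t_0$. The vectors $J_i'(t_0)$, $i\leq m$, are independent and orthogonal to the independent vectors $J_i(t_0)$, $i>m$. So $\det(J_1,\dots,J_d)$ has a zero of order exactly $m$ at $t_0$, which gives the first assertion.

In particular, for each pair (initial vector, Lagrangian space) there is $t\in[0,a]$ such that $J\mapsto J(t)$ is injective. The inequality then holds at this time with a uniform constant in a neighbourhood of the pair. We conclude by compactness of the set of pairs.
\end{proof}

The following Lemma turns an approximate geodesic into a true one, and lets us move its endpoint.

\begin{Lem}\label{move}
There is $K_0$, depending only on $M$, with the following property. Let $t\geq1$, $K\geq\max(t,K_0)$, and let $c:[0,t]\to M$ be a smooth curve with $|c'|\leq2$ and $|c''|\leq K^{-10}$. Let $\mathcal V$ be the space of solutions of $J''+R(J,c')c'=0$ with $J(0)=0$. Suppose that for all $J\in\mathcal V$,
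\begin{equation}\label{hyp}
\|J(s)\|\leq K\|J(s')\|\quad(0\leq s\leq s'\leq t),\qquad\|J(t)\|\leq K|J(t)| .
\end{equation}
Then, for every $q$ with $\dist(q,c(t))\leq K^{-10}$, there is a geodesic $s\mapsto\exp_{c(s)}Y(s)$ from $c(0)$ to $q$ with $\|Y(s)\|\leq K^{-5}$ on $[0,t]$.
\end{Lem}

\begin{proof}
We work in a parallel orthonormal frame along $c$, where $R(\cdot,c')c'$ is a bounded symmetric matrix $R(s)$. No non-zero $J\in\mathcal V$ vanishes at $t$, so the problem
$$Y''+RY=f,\qquad Y(0)=Y(t)=0$$
has a unique solution $Y=\mathcal Gf$. We claim that $\sup\|\mathcal Gf\|\leq CK^4\sup|f|$.

Suppose $|f|\leq1$. For $J\in\mathcal V$ we have
$$|\langle Y',J\rangle(s)-\langle Y,J'\rangle(s)|=\Big|\int_0^s\langle f,J\rangle\Big|\leq K^2\|J(s)\| .$$
The space $\{(J(s),J'(s)),\ J\in\mathcal V\}$ is Lagrangian, so this means that $(Y(s),Y'(s))$ is at distance at most $K^2$ from it. Take $0=s_0<\dots<s_m=t$ with steps at most $1$ and $m\leq2K$, and choose $J_i\in\mathcal V$ with $\|(Y-J_i)(s_i)\|\leq K^2$. By Gronwall's lemma, $\|Y-J_i\|\leq CK^2$ on $[s_i,s_{i+1}]$. Therefore $\|J_{i+1}-J_i\|$ is at most $CK^2$ at $s_{i+1}$, and at most $CK^3$ on $[0,s_{i+1}]$ by (\ref{hyp}). Finally $|J_m(t)|\leq K^2$, so $\|J_m\|\leq K^4$ on $[0,t]$. The claim follows by writing, on $[s_i,s_{i+1}]$,
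$$Y=(Y-J_i)+\sum_{j=i}^{m-1}(J_j-J_{j+1})+J_m .$$

For small $Y$, the curve $\exp_cY$ is a geodesic if and only if $Y''$ equals a certain smooth function of $(Y,Y')$ and of the frame, $c'$ and $c''$. These last parameters stay in a compact set. This function is equal to $-c''$ at $(Y,Y')=0$, and its linear part is given by the Jacobi equation when $c''=0$. So the equation is
$$Y''+RY=-c''+\mathcal N(s,Y,Y'),$$
where $\mathcal N(s,0,0)=0$ and $\mathcal N(s,\cdot)$ is $CK^{-5}$-Lipschitz on the ball of radius $K^{-5}$. Put $Y_0(s)=\frac st\exp_{c(t)}^{-1}(q)$. The map
$$Y\mapsto Y_0+\mathcal G\big(-RY_0-c''+\mathcal N(\cdot,Y,Y')\big)$$
sends $0$ to a field of norm at most $CK^{-6}$, and it is $CK^{-1}$-Lipschitz on the ball $\sup\|Y\|\leq K^{-5}$. For $K$ large it has a fixed point in this ball.
\end{proof}

The last Lemma is used in the two constructions.

\begin{Lem}\label{fill}
Let $(g_r)_{0\leq r\leq r_1}$ be a smooth family of metrics on $S^{d-1}$ with $\partial_rg_r>0$. We can modify it for $r$ in an arbitrarily small neighbourhood of $0$ so that $dr^2+g_r$ is a smooth metric on the closed ball of radius $r_1$, for which the Hessian of $r^2$ is positive definite.
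\end{Lem}

\begin{proof}
Let $g_{can}$ be the round metric and take $\eta$ so small that $r^2g_{can}<g_r$ for $r\leq2\eta$. Let $\vartheta(r)$ be a non-decreasing function, equal to $0$ for $r\leq\eta$ and to $1$ for $r\geq2\eta$. Replace $g_r$ by $(1-\vartheta)r^2g_{can}+\vartheta g_r$. The derivative of this family is positive for $r>0$ and the metric is Euclidean near the centre. The Hessian of $r^2$ is $2dr^2+r\partial_rg_r$.
\end{proof}

\section{\bf Proofs of the Theorems}

\subsection{\bf Pesin's theory and perturbations of the cocycle}\label{pesin}

Let $\mu$ be as in Theorem \ref{th1}. For $v\in SM$, put $\mathbb E_v=T_{\pi v}M\times T_{\pi v}M$ and $V=\{0\}\times T_{\pi v}M$. Let $A(v):\mathbb E_v\to\mathbb E_{\varphi_1v}$ be the map $(J(0),J'(0))\mapsto(J(1),J'(1))$ on the Jacobi fields along $\gamma_v$. As usual, $T_vSM$ is a hyperplane of $\mathbb E_v$ on which $A(v)=D\varphi_1$.

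By Oseledets' theorem, $\mathbb E_v=E^s(v)\oplus E^{cu}(v)$ almost everywhere, where $E^s$ corresponds to the negative exponents and $E^{cu}$ to the other ones. The cocycle is symplectic, so $\dim E^s=k$, and $k\geq1$ by Ruelle's inequality. The tangential part of a Jacobi field is affine in time, so $E^s$ consists of normal fields. Fix $\delta_0\in(0,1)$ such that the negative exponents are at most $-10\delta_0$. In what follows $\delta$ belongs to the sequence $(\delta_0/m)_{m\geq1}$.

We use the following classical facts, valid for $\mu$-almost every $v$ (see \cite{BaP} for the first two and \cite{BK} for the third).

\medskip

1) {\it Lyapunov norms.} For each $\delta$ there are measurable norms $|\cdot|_\delta$ and a measurable function $\ell_\delta$ with $\ell_\delta(\varphi_1v)\leq e^\delta\ell_\delta(v)$, such that for $\xi=\xi^s+\xi^{cu}\in\mathbb E_v$,
$$\|\xi\|\leq|\xi|_\delta=|\xi^s|_\delta+|\xi^{cu}|_\delta\leq\ell_\delta(v)\|\xi\|,$$
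$$|A(v)\xi^s|_\delta\leq e^{-9\delta_0}|\xi^s|_\delta,\qquad|A(v)\xi^{cu}|_\delta\geq e^{-\delta}|\xi^{cu}|_\delta .$$

2) {\it Stable manifolds.} There is a $C^1$ disc $W(v)\subset SM$ of dimension $k$, tangent to $E^s(v)$ at $v$, such that $\dist(\varphi_sw,\varphi_sv)\leq C(v)e^{-5\delta_0s}\dist(w,v)$ for $w\in W(v)$ and $s\geq0$.

3) {\it Brin--Katok's theorem.} If $B_T(v,\eta)$ is the ball of radius $\eta$ for the distance $\max_{0\leq s\leq T}\dist(\varphi_s\cdot,\varphi_s\cdot)$, then $\lim_{\eta\to0}\liminf_{T}-\frac1T\log\mu(B_T(v,\eta))=h_\mu$.

\medskip

The Wronskian of two fields of $E^s(v)$ is constant and tends to $0$, so $E^s(v)$ is contained in a Lagrangian space. By Lemma \ref{twist}, $E^s(\varphi_sv)\cap V=\{0\}$ outside a countable set of times. By Fubini's theorem, $E^s(v)\cap V=\{0\}$ almost everywhere.

Put $S=\pi(\supp\mu)$ and fix a countable basis of open sets of $M$. By removing countably many sets of small measure, we find a compact set $\Lambda\subset\supp\mu$ with $\mu(\Lambda)>0$ on which the following properties hold uniformly.

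\begin{itemize}
\item[(a)] Each $\ell_\delta$ is bounded, and $\|\xi^s\|\leq C\|\xi^{cu}\|$ for $\xi\in V$.
\item[(b)] For each $\delta$ there is $\eta>0$ such that $\mu(B_T(v,\eta))\leq e^{-(h_\mu-\delta)T}$ for $T$ large.
\item[(c)] For each $\delta$ and each set $O'$ of the basis which meets $S$, the arc $\gamma_v([T,(1+\delta)T])$ meets $O'$ for $T$ large.
\end{itemize}

The last one comes from Birkhoff's theorem. We now show that a vertical vector is never much contracted, even after a perturbation of the cocycle. It is important that $\epsilon_0$ does not depend on $\delta$.

\begin{Lem}\label{cocycle}
There is $\epsilon_0>0$ with the following property. Let $v\in\Lambda$ and let $B_j:\mathbb E_{\varphi_jv}\to\mathbb E_{\varphi_{j+1}v}$ be linear maps with $\|B_j-A(\varphi_jv)\|\leq\epsilon_0e^{-5\delta_0j}$. Let $\xi_0\in V$ and $\xi_{j+1}=B_j\xi_j$. Then, for every $\delta\leq\delta_0/2$,
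$$\|\xi_i\|\leq C_\delta e^{3\delta j}\|\xi_j\|\qquad(0\leq i\leq j),$$
where $C_\delta$ is independent of $v$, $(B_j)$ and $\xi_0$.
\end{Lem}

\begin{proof}
Put $a_j=|\xi_j^s|_\delta$ and $b_j=|\xi_j^{cu}|_\delta$. By 1) and (a),
$$a_{j+1}\leq e^{-9\delta_0}a_j+e_j(a_j+b_j),\qquad b_{j+1}\geq e^{-\delta}b_j-e_j(a_j+b_j),$$
with $e_j=C_\delta\epsilon_0e^{-4\delta_0j}$.

Take first $\delta=\delta_0$. We have $a_0\leq C_0b_0$ for a uniform $C_0\geq1$. If $a_j\leq C_0e^{-2\delta_0j}b_j$, then
$$a_{j+1}\leq(e^{-9\delta_0}+C\epsilon_0)C_0e^{-2\delta_0j}b_j,\qquad b_{j+1}\geq(e^{-\delta_0}-C\epsilon_0)b_j .$$
So for $\epsilon_0$ small this inequality propagates to all $j$. It gives $\|\xi_j^s\|\leq Ce^{-\delta_0j}\|\xi_j^{cu}\|$.

Now take $\delta\leq\delta_0/2$. By the last estimate, there is a uniform $j_\delta$ such that $a_j\leq b_j$ and $b_{j+1}\geq e^{-2\delta}b_j$ for $j\geq j_\delta$. For $j_\delta\leq i\leq j$ we obtain
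$$\|\xi_i\|\leq2b_i\leq2e^{2\delta j}b_j\leq C_\delta e^{3\delta j}\|\xi_j\| .$$
The indices below $j_\delta$ only change the constant, because the $B_j^{-1}$ are uniformly bounded when $\epsilon_0$ is small.
\end{proof}

\subsection{\bf Proof of Theorem \ref{th1}}

We first choose $D$ and many separated orbits which start very near one vector. Then we attach to each of them a geodesic from $p\in D$, whose endpoint is free in a ball of almost subexponential size. Finally we find points which belong to many of these balls. This way of counting, with Brin--Katok's theorem and a pigeonhole argument at a scale adapted to the zero exponents, is the one used by H. De Th\'elin to bound preimage entropies from below (proof of Theorem 3 in \cite{De}). The use of the projection of a weak stable manifold comes from \cite{BP2}.

\subsubsection{Construction of $D$ and of the separated orbits}

Since $\dim SM=2d-1$, a covering argument shows that the set of $v\in\Lambda$ with $\mu(\Lambda\cap B(v,2^{-j}))<2^{-j(2d-1/2)}$ has measure $O(2^{-j/2})$. By the Borel--Cantelli lemma, we can fix $v\in\Lambda$ which satisfies 2) and
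\begin{equation}\label{density}
\mu(\Lambda\cap B(v,r))\geq r^{2d}\qquad\mbox{for all small }r .
\end{equation}
The differential of $(u,w)\mapsto\gamma_w(u)$, defined on $\Rr\times W(v)$, is $(u,J)\mapsto uv+J(0)$ at the point $(0,v)$. It is injective, because $J$ is normal and $E^s(v)\cap V=\{0\}$. So for $\epsilon_1$ small,
$$D=\{\gamma_w(u),\ |u|<\epsilon_1,\ w\in W(v),\ \dist(w,v)<\epsilon_1\}$$
is an embedded disc of dimension $k+1$. We will reduce $\epsilon_1$ once more, in terms of $\epsilon_0$ and $C(v)$ only.

Fix $p=\gamma_w(u)\in D$, an open set $O$ which meets $S$, and $\delta\leq\delta_0/10$. Let $L>0$ be such that $\varphi_s$ is $e^{Ls}$-Lipschitz for $s\geq0$. For $T$ large, put
$$K=e^{4\delta T},\qquad\tau=9\delta T/\delta_0<T,\qquad r=e^{-(L+6\delta_0)\tau}.$$
Take $\eta$ given by (b) and a maximal $(T,\eta)$-separated family $v_1,\dots,v_N$ in $\Lambda\cap B(v,r)$. The balls $B_T(v_i,\eta)$ cover this set, so (\ref{density}) gives
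\begin{equation}\label{number}
N\geq r^{2d}e^{(h_\mu-\delta)T}.
\end{equation}
For $0\leq s\leq\tau$ we have $\dist(\varphi_sv_i,\varphi_sv)\leq e^{-6\delta_0\tau}$. In particular the separation occurs at times in $[\tau,T]$, and
\begin{equation}\label{close}
\dist(\varphi_sv_i,\varphi_sw)\leq\big(C(v)\epsilon_1+e^{-\delta_0\tau}\big)e^{-5\delta_0s}\qquad(0\leq s\leq\tau).
\end{equation}

\subsubsection{Construction of the geodesics starting from $p$}

Let $c_i:[u,\infty)\to M$ be equal to $\gamma_w$ on $[u,\tau-1]$ and to $\gamma_{v_i}$ on $[\tau,\infty)$. On $[\tau-1,\tau]$, we write $\gamma_w=\exp_{\gamma_{v_i}}Z$ and we define $c_i$ by multiplying $Z$ by a cut-off function. By (\ref{close}), $Z$ is $O(e^{-5\delta_0\tau})$ in the $C^2$ norm. So $c_i(u)=p$ and, for $T$ large,
$$|c_i'|\leq2,\qquad|c_i''|\leq Ce^{-45\delta T}\leq K^{-10}.$$

Consider the equation $J''+R(J,c_i')c_i'=0$ and the space $\mathcal V_i$ of its solutions which vanish at the time $u$. Let $B_0$ be its resolvent from $u$ to $1$, and $B_j$ its resolvent from $j$ to $j+1$ for $j\geq1$. We identify the tangent spaces along $c_i$ with those along $\gamma_{v_i}$ by parallel transport on short geodesics. This preserves $V$. By (\ref{close}), if $\epsilon_1$ is small enough and $T$ is large, we have $\|B_j-A(\varphi_jv_i)\|\leq\epsilon_0e^{-5\delta_0j}$ for all $j$. Lemma \ref{cocycle} then gives, for $J\in\mathcal V_i$,
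$$\|J(s)\|\leq C_\delta e^{3\delta s'}\|J(s')\|\leq K\|J(s')\|\qquad(u\leq s\leq s'\leq(1+\delta)T+1).$$

Take a set $O'$ of the basis which meets $S$, and $a\in(0,1)$, such that the closed $a$-neighbourhood of $O'$ is contained in $O$. After the time $\tau$, $\mathcal V_i$ is a Lagrangian space of Jacobi fields along $\gamma_{v_i}$. By (c) and Lemma \ref{twist}, there is $t_i\in[T,(1+\delta)T+1]$ such that
$$q_i:=c_i(t_i)\in O\cap S,\qquad\|J(t_i)\|\leq C_a|J(t_i)|\leq K|J(t_i)|\quad(J\in\mathcal V_i).$$

So Lemma \ref{move} applies to $c_i$ on $[u,t_i]$. For every $q\in B(q_i,K^{-10})$, it gives a geodesic from $p$ to $q$. Its speed is $1+O(K^{-5})$, so its length is at most $T'=(1+\delta)T+3$. If $w_i$ is its unit initial vector, then
$$\dist(\varphi_{s-u}w_i,\varphi_sv_i)\leq CTK^{-5}<\eta/2\qquad(\tau\leq s\leq T).$$
Therefore different indices $i$ give different geodesics.

\subsubsection{End of the proof}

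We can cover $M$ by $CK^{10d}$ sets of diameter at most $K^{-10}/2$. One of them contains at least $NK^{-10d}/C$ of the points $q_i$, counted with multiplicity. Let $q_*\in O\cap S$ be one of these points. By (\ref{number}),
\begin{equation}\label{ball}
n_{T'}(p,q)\geq NK^{-10d}/C\geq e^{(h_\mu-C_1\delta)T}\qquad\mbox{for all }q\in B(q_*,K^{-10}/2),
\end{equation}
where $C_1$ depends only on $d$, $L$ and $\delta_0$. This holds for all large $T$.

Integrating on this ball, we get
$$\liminf_{T\to\infty}\frac1T\log N_T(p)\geq\frac{h_\mu-(C_1+40d)\delta}{1+\delta},$$
and we let $\delta\to0$. Since $O$ and $\delta$ are arbitrary, (\ref{ball}) also shows that for each $m\geq1$ the set
$$\{q\in S,\ \exists T\geq m,\ n_T(p,q)\geq e^{(h_\mu-1/m)T}\}$$
contains a dense open subset of $S$. By Baire's theorem, $\sigma(p,q)\geq h_\mu$ on a residual subset of $S$.

Finally, $\sigma_p\leq h_{top}$ for all $p$ by Proposition \ref{known}. If $h_{top}=0$, then $\Omega=M$ and $\sigma(p,q)\geq0$ for all pairs. Otherwise we apply what precedes to an ergodic measure of maximal entropy, which exists because the flow is $C^\infty$ \cite{Ne}. \qed

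\subsection{\bf Proof of Theorem \ref{th2}}

The metric is a long cylinder $S^2\times[-L,L]$, closed by two balls. Metrics of this shape appear in \cite{BG}, after A. Weinstein, and a long cylinder is used in \cite{BP2} to make exponents small. Here we choose the profile so that the central sphere has strictly more entropy than all the other levels of a first integral.

\subsubsection{Construction of the metric}

By \cite{KW} and a rescaling, there is a $C^\infty$ metric $g_S$ on $S^2$ with topological entropy $1$. Let $\kappa_0^2$ be a bound for the absolute value of its curvature. Fix $I_0\in(0,1/2)$ with $\kappa_0I_0\leq1/8$, an even integer $m>2/I_0$, and $b>0$ with $1+e^b=I_0^{-2}$.

Choose a smooth even function $\psi$ on $\Rr$, positive outside $0$, such that
$$\psi(0)=0,\qquad z\psi'(z)\geq m\psi(z),\qquad\psi(z)=e^z\quad\mbox{for }z\geq m+1 .$$
For this, take $\psi'/\psi$ equal to $m/z$ on $(0,m]$, to $1$ on $[m+1,\infty)$, and to a convex combination of both in between. For $L\geq m+1$, put $a(z)=1+e^{-L}\psi(z)$ and consider the metric
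$$dz^2+a(z)^{-1}g_S,\qquad|z|\leq L+b+1 .$$
For $|z|\geq L$, in the variable $r=L+b+1-|z|$, it has the form $dr^2+g_r$ with $\partial_rg_r>0$ and it does not depend on $L$. We apply Lemma \ref{fill} at both ends, with a modification inside $r<1$. We obtain a metric on $S^3$. In the two balls $|z|\geq L$, the curvature is bounded and, by strict convexity, geodesics leave after a bounded time. These bounds are independent of $L$.

The sphere $z=0$ is totally geodesic, so $h_{top}\geq1$. On the cylinder $|z|\leq L+b$, the $g_S$-norm $I$ of the momentum along $S^2$ is a first integral, and
$$\dot z^2+a(z)I^2=1,\qquad\ddot z=-\tfrac12a'(z)I^2 .$$
The projection on $S^2$ follows a geodesic of $g_S$ with speed $a(z)I$. A geodesic with $I>I_0$ never leaves the cylinder. So for $I_0\leq I_1<1$, the complement $X(I_1)$ of the set of vectors over the cylinder with $I>I_1$ is closed and invariant.

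If $p$ is not on the sphere $z=0$, then $\pi^{-1}(p)\subset X(I_1)$ for some $I_1<1$, because $I^2\leq1/a(z)$. By Proposition \ref{known} and the variational principle, it is enough to bound the entropy of the ergodic measures $\nu$ on $X(I_1)$ by a constant smaller than $1$.

\subsubsection{End of the proof}

Suppose first that $\nu$ is carried by a level $I\in(I_0,I_1]$. The motion of $z$ is then periodic, with some period $P$. We write $\langle\cdot\rangle$ for the mean over a period. We have
$$1-I^2-I^2\langle a-1\rangle=\langle\dot z^2\rangle=-\langle z\ddot z\rangle\geq\frac m2I^2\langle a-1\rangle ,$$
so $I^2\langle a-1\rangle\leq2(1-I^2)/(m+2)$. On this level, $\varphi_P$ is the product of the identity of a circle with the time $PI\langle a\rangle$ of the geodesic flow of $g_S$. Hence
$$h_\nu\leq I\langle a\rangle\leq1-\frac{(1-I)(mI-2)}{(m+2)I},$$
and the maximum of the right side on $[I_0,I_1]$ is smaller than $1$.

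Otherwise $\nu$ is carried by $X(I_0)$. For $|z|\leq L$ we have $a\leq2$, so $\dot z^2\geq1/2$. With $f=a^{-1/2}$, the eigenvalues of the curvature tensor are $-f''/f$ on the planes containing $\partial_z$, and $(K_S-f'^2)/f^2$ on the horizontal plane, where $K_S$ is the curvature of $g_S$. The square of the horizontal speed is $aI^2$. So in this region
$$\kappa\leq\kappa_0^2a^2I^2+Ce^{|z|-L}\leq\frac1{16}+Ce^{|z|-L}.$$
Each crossing of the region takes a time at least $2L$, and the integral of the last term during a crossing is bounded. Between two crossings, the integral of $\kappa$ is bounded too. For $L$ large, we obtain
$$\int_0^T\kappa\leq\Big(\frac1{16}+\frac CL\Big)T+C\leq\frac T9+C .$$
By Proposition \ref{curvature}, the exponents of $\nu$ are at most $1/3$. At most two of them are positive, so $h_\nu\leq2/3$ by Ruelle's inequality. \qed

\subsection{\bf Proof of Theorem \ref{th3}}

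The entropy will come from a totally geodesic hyperbolic surface $\Sigma$, placed in a ball of fixed size which we call the core. The rest of $M$ is dilated by a large factor $\lambda$, so that its curvature is small. This alone is not enough, because a geodesic could make repeated long stays near $\Sigma$.

To prevent this, we arrange that a geodesic which stays a time $t$ in the core enters and leaves it at distance $O(t^{-2})$ from a fixed family of rays. These rays spiral towards a very degenerate closed geodesic, which retains our geodesic during a time larger than $\lambda t$. We construct first this closed geodesic, then the core, and then we glue them.

\subsubsection{Construction of a slow geodesic in the plane}

We denote by $(\rho,z_1)$ the coordinates of $\Rr^2$.

\begin{Lem}\label{plane}
There is a $C^\infty$ metric $g_P$ on $\Rr^2$, Euclidean outside a compact subset of $(4,9)\times(-\frac12,\frac12)$, such that the geodesic $\gamma$ with $\gamma(0)=(3,0)$ and $\gamma'(0)=\partial_\rho$ has the following properties.

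1) The closure $\Gamma$ of $\gamma([0,\infty))$ is the union of this ray and of a closed geodesic. It is contained in $[3,9)\times(-\frac12,\frac12)$.

2) For $m>0$ small, a unit speed geodesic whose initial vector is at distance at most $m$ from $\gamma'(0)$ stays at distance at most $Cm^{1/5}$ from $\Gamma$ during the time $[0,m^{-3/5}/C]$.
\end{Lem}

\begin{proof}
{\bf Step 1: the return map.} We prescribe a jet of a return map by a perturbation of the metric, in the spirit of \cite{KT}. Near the equator of the unit sphere, let $\theta\in\Rr/2\pi\Zz$ be the longitude and $u$ the tangent of the latitude. The geodesic curvature of a graph $u(\theta)$ is $(u''+u)(1+O(u^2+u'^2))$. Multiply the metric by $e^{2\phi}$ with $\phi=b(\theta)u^6/6$. The new geodesics are the curves whose spherical geodesic curvature is the normal derivative of $\phi$. Near the equator they satisfy
$$u''+u=b(\theta)u^5+O(|(u,u')|^6).$$
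By variation of constants, the return map in the coordinates $w=(x,y)=(u(0),u'(0))$ is
$$F(w)=(x-\partial_yP,\ y+\partial_xP)+O(|w|^6),\qquad P=\frac16\int_0^{2\pi}b(\theta)(x\cos\theta+y\sin\theta)^6d\theta .$$
The seven functions $\cos^j\theta\sin^{6-j}\theta$ are independent, so we can choose $b$ such that $P=x^5y$. Then
$$F(x,y)=(x-x^5,\ y+5x^4y)+O(|w|^6).$$
As $F$ is smooth, the differential of the remainder is $O(|w|^5)$.

\medskip

{\bf Step 2: an orbit which converges to $0$.} Let $\mathcal D=\{0<x\leq x_0,\ |y|\leq x^{3/2}\}$ with $x_0$ small. The image $(\tilde x,\tilde y)$ of a point of $\mathcal D$ satisfies $0<\tilde x<x$. If $y=\pm x^{3/2}$, then
$$\pm\tilde y\geq x^{3/2}+5x^{11/2}-Cx^6>\tilde x^{3/2}.$$
So a point of the upper edge leaves $\mathcal D$ upwards at the next step, and a point of the lower edge leaves it downwards. It follows that, in the segment $\mathcal D\cap\{x=x_0\}$, the points whose first exit is upwards and those whose first exit is downwards form two disjoint non-empty open sets. By connectedness, there is an orbit $w_j=(x_j,y_j)$, $j\geq0$, which stays in $\mathcal D$. We have $x_j\to0$ and $x_{j+1}^{-4}-x_j^{-4}\to4$, so $x_j^4\sim1/(4j)$.

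On the ball $B(w_j,j^{-1/3})$ we have $x\sim x_j$ and $y=o(x_j)$. So for $j$ large, on this ball,
$$\|DF\|\leq1+(5+o(1))x_j^4\leq1+\frac4{3j}.$$
If $|w-w_0|\leq m$, we obtain by induction $|F^j(w)-w_j|\leq Cj^{4/3}m$, as long as this bound is smaller than $j^{-1/3}$. Therefore, with another constant,
\begin{equation}\label{slow}
|F^j(w)-w_j|\leq Cm^{1/5}\qquad\mbox{for }0\leq j\leq m^{-3/5}/C .
\end{equation}

{\bf Step 3: embedding in the plane.} The geodesic $\gamma_0$ of $w_0$ is asymptotic to the equator and different from it. Let $u_0>0$ be a regular value taken by $|u|$ on $\gamma_0$. At the last time where $|u|=u_0$, the geodesic enters transversally the annulus $|u|\leq u_0$, and afterwards it stays in its interior. Embed a neighbourhood of this annulus in $(4,9)\times(-\frac12,\frac12)$, with the entry point on the outer boundary. Extend the segment $[3,4]\times\{0\}$ by a smooth embedded arc in this rectangle, outside the annulus, which ends with the piece of $\gamma_0$ just before the entry point.

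Take coordinates $(s,y)$ along this arc, in which it is $y=0$, and which are Fermi coordinates near both ends. The conditions
$$g(\partial_s,\partial_s)=1+O(y^2),\qquad g(\partial_s,\partial_y)=O(y)$$
imply that the arc is a geodesic of $g$, and they are preserved by partitions of unity. So we can glue the Euclidean metric, the metric $ds^2+dy^2$ along the arc and the metric of the annulus into a metric $g_P$ for which $\gamma$ follows the arc and then $\gamma_0$. This gives 1). A turn around the annulus takes a time close to $2\pi$ and the flow is Lipschitz on bounded times, so 2) follows from (\ref{slow}).
\end{proof}

\subsubsection{Construction of the core}

From now on we describe a metric by its dual quadratic form on the cotangent bundle. Let $\Sigma$ be a closed orientable surface of curvature $-1$ and put $l=d-3\geq1$. Since $\Sigma$ embeds in $\Rr^3$, the sphere $S^{d-1}$ contains an open set $\Sigma\times\Rr^l$. Let $z=(z_1,\dots,z_l)$ be the coordinate on $\Rr^l$, $p_z$ its momentum, and $I$ the norm of the momentum along $\Sigma$. Put
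$$\zeta=|p_z|^2+|z|^2I^2,\qquad\mathcal T=\Sigma\times(-1,1)^l .$$
Let $Q$ be the dual form of a metric on $S^{d-1}$ with $Q=I^2+\zeta$ over $\Sigma\times[-2,2]^l$. Put $Z=Q-\vartheta(z)I^2$, where $0\leq\vartheta\leq1$ is equal to $1$ on $[-1,1]^l$ and has its support in $(-2,2)^l$. Then $Z\geq0$, $Z=\zeta$ over $\mathcal T$, and a non-zero covector has $Z=0$ only if $z=p_z=0$.

Choose smooth functions $\alpha>0$ and $\beta\geq0$ on $[0,\infty)$ such that

\begin{itemize}
\item $\alpha(1)=1$, $\alpha'(r)=-(r-1)^2$ near $1$, $\alpha'<0$ outside $1$, and $\alpha(r)=r^{-2}$ for $r\geq2$;
\item $\beta'\leq0$, $\beta'(1)<0$, and $\beta(r)=0$ for $r\geq2$.
\end{itemize}

In polar coordinates on $\Rr^d$, consider the metric with dual form
$$p_r^2+\alpha(r)Q+\beta(r)Z ,$$
modified inside $r<1/2$ by Lemma \ref{fill}. We call it $g_0$. The {\it core} is the ball $r\leq2$, and outside it $g_0$ is a cone. For $r\geq1/2$, the geodesics satisfy
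\begin{equation}\label{radial}
\ddot r=-\tfrac12\big(\alpha'(r)Q+\beta'(r)Z\big)\geq0 .
\end{equation}
So $r^2$ is convex along all the geodesics, and the set of times that a geodesic spends in the core is an interval.

If this interval is $\Rr$, then $r$ is constant. By Lemma \ref{fill} and (\ref{radial}), this forces $r=1$ and $Z=0$. So the unit covectors whose orbit stays in the core are those of
$$\mathcal K=\{r=1,\ p_r=0,\ z=p_z=0,\ I=1\}.$$
This set is invariant, and the flow on it is the geodesic flow of $\Sigma$, whose entropy is $1$.

\begin{Lem}\label{core}
For $t$ large, a unit speed geodesic of $g_0$ which spends a time at least $t$ in the core is contained in $\{r\geq1-o(1)\}\times\mathcal T$, and along it
$$1/2\leq I\leq2,\qquad|z|+|p_z|\leq Ct^{-2}.$$
Here $o(1)$ tends to $0$ when $t\to\infty$, uniformly with respect to the geodesic.
\end{Lem}

\begin{proof}
By compactness, in the middle of a stay of length $t$ the covector is at distance $o(1)$ from $\mathcal K$. At this time $I=1+o(1)$ and $\zeta=o(1)$. Over $\{r>1/2\}\times\mathcal T$, the dual form is $p_r^2+\alpha I^2+(\alpha+\beta)\zeta$, so $I$ and $\zeta$ are first integrals. The inequalities $\alpha(r)I^2\leq1$ and $|z|^2I^2\leq\zeta$ show that the geodesic never leaves this region and that $r\geq1-o(1)$. It remains to prove that $\zeta\leq Ct^{-4}$.

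On $[1/2,2]$, the functions $-\alpha'(r)/(r-1)^2$ and $(r-1)^2-\beta'(r)$ are bounded below by a positive constant. Since $Q\geq1/4$ and $\zeta\leq1$, (\ref{radial}) gives
$$\ddot r\geq c\big((r-1)^2+\zeta\big)$$
in the core, with a fixed $c>0$. If $\zeta>0$, the function $f(s)=\zeta^{-1/2}(r(\zeta^{-1/4}s)-1)$ satisfies $f''\geq c(f^2+1)$ on an interval of length $\zeta^{1/4}t$.

The length of such an interval is bounded in terms of $c$. Indeed, after cutting it at the minimum of $f$, and reversing the time if necessary, we can suppose that it starts at $0$ and that $f'\geq0$. Then $f'(1)\geq c$, and for $s\geq1$,
$$f'(s)^2\geq c^2+2c\int_{f(1)}^{f(s)}x^2dx\geq c^2+\frac c6\big(f(s)-f(1)\big)^3 .$$
So $s\leq1+\int_0^\infty(c^2+cx^3/6)^{-1/2}dx$. We conclude that $\zeta^{1/4}t\leq C$.
\end{proof}

\subsubsection{Construction of the metric on $M$}

Identify an open set of $M$ with $\Rr^d$, and let $\rho$ be the radial coordinate. We fix a metric $G$ on $M\setminus\{\rho<1\}$ with the following properties.

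\begin{itemize}
\item For $1\leq\rho\leq2$, it is the cone with dual form $p_\rho^2+\rho^{-2}Q$.
\item On $[2,3]\times\mathcal T$, its dual form is
$$p_\rho^2+(1-\omega(\rho))\rho^{-2}(I^2+\zeta)+\omega(\rho)(I^2+|p_z|^2),$$
where $0\leq\omega\leq1$ is equal to $0$ near $2$ and to $1$ near $3$.
\item On $[3,10]\times\mathcal T$, it is the Riemannian product of $g_P$ in the variables $(\rho,z_1)$, of the Euclidean metric in $(z_2,\dots,z_l)$, and of $\Sigma$.
\end{itemize}

These formulas define a smooth metric near the closure of the union of the three regions, so $G$ exists.

For $\lambda\geq4$, let $g_\lambda$ be equal to $\lambda^2G$ on $M\setminus\{\rho<1\}$, and to $g_0$ on $\{\rho\leq2\}$ with $r=\lambda\rho$. The two definitions agree on the cone. Since the flow of $g_\lambda$ contains $\mathcal K$, we have $h_{top}\geq1$. The exceptional set is
$$E=\{1\leq r\leq3\lambda,\ z=0\}\ \cup\ \{(\rho,z_1)\in\Gamma,\ z_2=\dots=z_l=0\},$$
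where the coordinate in $\Sigma$ is free. It is compact and it is the product of $\Sigma$ with a countable union of smooth arcs, so its Hausdorff dimension is $3$.

From now on the constants $C$ do not depend on $\lambda$. A {\it visit} of a unit speed geodesic of $g_\lambda$, defined on $\Rr$, is a maximal interval of times $[a,b]$ during which it is in the ball $\mathcal B=\{r\leq\lambda\}$. The ends $a$ and $b$ may be infinite. By convexity, a geodesic which leaves $\mathcal B$ reaches $r=2\lambda$ before it comes back. So two visits are separated by a time at least $\lambda$. The next Lemma says that a long stay in the core is preceded by a much longer absence.

\begin{Lem}\label{absence}
There is $t_*$, independent of $\lambda$, with the following property. Suppose that a geodesic spends a time at least $t\geq t_*$ in the core during a visit $[a,b]$. Then it is outside $\mathcal B$ during $[a-\lambda t,a)$. Moreover, it is at distance at most $\eta_\lambda(t)$ from $E$ during $[a-\lambda t,b]$, where $\eta_\lambda(t)\to0$ when $t\to\infty$.
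\end{Lem}

\begin{proof}
During $[a,b]$, the assertion on the distance follows from Lemma \ref{core}. If $a=-\infty$, there is nothing else to prove. Otherwise, we reverse the time at $a$ and we divide the lengths by $\lambda$, which divides the momenta $I$ and $p_z$ by $\lambda$. We obtain a unit speed geodesic of $G$ which starts outwards from $\rho=1$, with $I\leq1/2$ and $|z|+|p_z|\leq Ct^{-2}$. We must follow it during the time $t$.

On $[1,3]\times\mathcal T$, the function $I$ is a first integral, and $(\rho,p_\rho,z,p_z)$ satisfies a smooth differential equation with parameter $I\in[0,1/2]$, which does not involve $\lambda$. The set $z=p_z=0$ is invariant, and on it $\dot\rho^2\geq1-I^2\geq3/4$. By Gronwall's lemma, for $t$ large our geodesic goes to $\rho=3$ in a bounded time, with $\dot\rho\geq1/2$ and $|z|+|p_z|\leq Ct^{-2}$ on the way.

It then enters the region where $G$ is a product. Its projection on the plane $(\rho,z_1)$ is a geodesic of $g_P$ with speed in $[1/2,1]$, whose unit initial vector is at distance at most $m=Ct^{-2}$ from $\gamma'(0)$. The time $m^{-3/5}/C$ of Lemma \ref{plane} is of order $t^{6/5}$, so it exceeds $t$ for $t$ large. Hence this projection stays at distance $O(t^{-2/5})$ from $\Gamma$ during the time $t$. Meanwhile $z_2,\dots,z_l$ are affine functions of the time, so they remain $O(t^{-1})$. In particular the geodesic stays in the product region and does not meet $\mathcal B$. We conclude by multiplying the lengths by $\lambda$.
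\end{proof}

\subsubsection{End of the proof}

Let $p\notin E$. Choose $t_p\geq t_*$ such that $\eta_\lambda(t)<\dist(p,E)$ for $t\geq t_p$. Consider any unit speed geodesic which is at $p$ at the time $0$. Let $[a_j,b_j]$, $j=1,\dots,n$, be its successive visits which meet $[0,T]$. We have $n\leq2+T/\lambda$. Let $t_j$ be the time spent in the core during $[a_j,b_j]\cap[0,T]$.

If $j\geq2$ and $t_j\geq t_*$, Lemma \ref{absence} shows that $[a_j-\lambda t_j,a_j)$ is contained in $(b_{j-1},a_j)\subset[0,T]$. If $t_1\geq t_p$, the same Lemma shows that $0\notin[a_1-\lambda t_1,b_1]$. Since $b_1\geq0$, the interval $[a_1-\lambda t_1,a_1)$ is then contained in $[0,T]$ too. All these intervals are disjoint, so
$$\sum_{j=1}^nt_j\leq t_p+nt_*+\frac T\lambda .$$

We can now estimate the integral of the curvature. In the core, $\kappa\leq C$. Outside $\mathcal B$, we have $\kappa\leq C\lambda^{-2}$. In the cone $2\leq r\leq\lambda$, we have $\kappa\leq Cr^{-2}$ and $(r^2)''=2$. During a visit there are at most two intervals in this cone on which $r$ is monotone, and on each of them $r^2\geq4+s^2$, where $s$ is the time counted from the lower end. So the cone contributes at most $C$ for each visit. Finally
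$$\int_0^T\kappa\leq C\sum_{j=1}^n(t_j+1)+\frac{CT}{\lambda^2}\leq\frac C\lambda T+C(1+t_p).$$
This bound is the same for all the geodesics starting from $p$. By Proposition \ref{curvature},
$$\sigma_p\leq(d-1)\sqrt{C/\lambda},$$
where $C$ depends neither on $p$ nor on $\lambda$. For $\lambda$ large this is smaller than $\epsilon$. The set $E$ has measure zero because $d\geq4$, so the assertion on pairs follows from Proposition \ref{known} and Fubini's theorem. \qed

\end{document}
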